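\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\D}{\langle D\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\bF}{\mathbf F}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ai}{\operatorname{Ai}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[The hydrostatic approximation in three dimensions]{Sobolev and optimal Gevrey stability of the hydrostatic approximation in three dimensions}
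\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the three-dimensional Navier--Stokes equations in a layer of thickness $\e$, in the regime where only the vertical viscosity survives as $\e\to0$. We introduce an open condition on the way the velocity turns with height, which replaces the convexity condition of the two-dimensional theory. Under this condition, and without smallness, we prove that the hydrostatic system is locally well-posed and that the hydrostatic limit holds with rate $\e^2$. If the stress is prescribed on both walls, Sobolev regularity suffices. If a wall is no-slip, Gevrey regularity of index $\frac32$ suffices. In that case the index is optimal: the hydrostatic system linearized at any smooth profile of our class has modes growing like $\exp(c|\xi|^{2/3}t)$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Presentation of the problem and related results}
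Consider an incompressible fluid of viscosity $\e^2$ in $\mathbb T^2\times(0,\e)$, driven by a constant horizontal force $\mathbf g\in\mathbb R^2$, such as a mean pressure gradient. After dividing the vertical variable and the vertical velocity by $\e$, the equations in $\mathcal S=\mathbb T^2_x\times(0,1)_z$ read
\begin{equation}\label{ANS}
\left\{\begin{aligned}
&\pa_tu^\e+u^\e\cdot\na u^\e+w^\e\pa_zu^\e-\Delta_\e u^\e+\na p^\e=\mathbf g,\\
&\e^2(\pa_tw^\e+u^\e\cdot\na w^\e+w^\e\pa_zw^\e-\Delta_\e w^\e)+\pa_zp^\e=0,\\
&\dv u^\e+\pa_zw^\e=0.
\end{aligned}\right.
\end{equation}
Here $u^\e\in\mathbb R^2$, the operators $\na,\dv,\Delta$ are horizontal, and $\Delta_\e=\e^2\Delta+\pa_z^2$. On each wall $z=j\in\{0,1\}$ we impose $w=0$ and one of the conditions
\begin{equation}\label{BC}
\text{(D)}\quad u=\mathbf c_j\quad\text{(no-slip)},\qquad\qquad\text{(N)}\quad\pa_zu=\mathbf c_j\quad\text{(prescribed stress)},
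\end{equation}
with constant $\mathbf c_j\in\mathbb R^2$. This includes a film between sliding plates, and a layer with a no-slip bottom and a wind stress on top. The formal limit is the hydrostatic Navier--Stokes system, also known as the primitive equations with only vertical viscosity:
\begin{equation}\label{HNS}
\pa_tu+u\cdot\na u+w\pa_zu-\pa_z^2u+\na p=\mathbf g,\qquad\pa_zp=0,\qquad\dv u+\pa_zw=0.
\end{equation}

If a horizontal viscosity is kept in the limit, the system is globally well-posed \cite{CT,CLT} and the limit is justified \cite{AG,LT,LTY}. In \eqref{HNS} nothing compensates for the derivative lost in $w=-\int_0^z\dv u$, and Renardy \cite{Re} found shear flows with growth rate $c|\xi|$ at frequency $\xi$. For general data one therefore works with analytic functions, as in \cite{KTVZ,LLT,PZZ}.

In two dimensions, convexity of the profile allows one to go below analyticity. For the inviscid system this is due to Brenier \cite{Br}, Grenier \cite{Gr} and Masmoudi and Wong \cite{MW1}. With no-slip walls, G\'erard-Varet, Masmoudi and Vicol \cite{GMV} proved well-posedness in the Gevrey class $\frac98$ and conjectured that the threshold is $\frac32$. The limit $\e\to0$ was justified in the class $\frac98$ by Wang, Wang and Zhang \cite{WWZ}, and in the class $\frac32$ by Wang and Wang \cite{WW}. G\'erard-Varet, Iyer and Maekawa \cite{GIM} reached the index $\frac32$ for the linearized hydrostatic system.

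The applications are three-dimensional, and there the convexity method meets two obstacles. First, a wave in the direction $e$ feels the profile $e\cdot u$, which cannot be strictly convex or concave for every $e$. Second, the equation for the vertical vorticity also loses a derivative, and the hydrostatic cancellation does not apply to it. To our knowledge, all earlier well-posedness results for \eqref{HNS} with data depending on both horizontal variables require analyticity. (The Gevrey result \cite{LY} concerns a hyperbolic variant of the equations.) The aim of this paper is to remove both obstacles.

\subsection{Statement of the main results}
We begin with the condition that replaces convexity.

\begin{definition}\label{def}
A real function $V\in C^3([0,1])$ is of \emph{type} (a) if $V''$ has no zero. It is of \emph{type} (b) if $V'$ has no zero and, for every zero $z_*\in[0,1]$ of $V''$,
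\begin{equation}\label{RS}
\int_0^1\Big(|\psi'|^2+\frac{V''}{V-V(z_*)}|\psi|^2\Big)dz>0\qquad\text{for all }\psi\in H^1_0\setminus\{0\}.
\end{equation}
A profile $U\in C^3([0,1];\mathbb R^2)$ is \emph{admissible} if for every unit vector $e$ the function $e\cdot U$ is of type (a) or of type (b).
\end{definition}

Inequality \eqref{RS} is a form of the classical criterion for inviscid stability of monotone flows; see \cite{RS,AH}. For $\tau\ge0$ set
\[
\|f\|_{X^{r,j}_\tau}=\sum_{i\le j}\big\|e^{\tau\D^{2/3}}\D^r\pa_z^if\big\|_{L^2(\mathcal S)},\qquad D=-i\na .
\]
Thus $X^{r,j}_0=H^r_xH^j_z$, while $\tau>0$ means Gevrey regularity of index $\frac32$ in $x$. Given $u_0$, let $w_0=-\int_0^z\dv u_0$ and let
\[
u_1=\mathbb P(\pa_z^2u_0+\mathbf g-u_0\cdot\na u_0-w_0\pa_zu_0),\qquad\mathbb Pf=f-\na\Delta^{-1}\dv\int_0^1f\,dz,
\]
be the initial value of $\pa_tu$. We assume the compatibility conditions
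\begin{equation}\label{comp}
w_0|_{z=1}=0,\qquad u_0\text{ satisfies \eqref{BC}},\qquad u_1\text{ satisfies \eqref{BC} with }\mathbf c_j=0,
\end{equation}
and the structural condition
\begin{equation}\label{adm}
u_0(x,\cdot)\text{ is admissible for every }x\in\mathbb T^2.
\end{equation}
Below $s_*\ge10$ is an absolute constant and $s\ge s_*$ is an integer.

\begin{theorem}\label{thmS}
Suppose that both walls are of type {\rm(N)}, and let $\tau_0=0$. Let $u_0\in X^{s+8,4}_{\tau_0}$ satisfy \eqref{comp} and \eqref{adm}. Then there are $T,C>0$ with the following properties.

{\rm(i)} System \eqref{HNS}, \eqref{BC} has a unique solution with data $u_0$ such that
\[
u\in L^\infty(0,T;X^{s,4}_{\tau_0/2}),\qquad\pa_tu\in L^\infty(0,T;X^{s,2}_{\tau_0/2}).
\]
On compatible data near $u_0$, the solution map is Lipschitz into $L^\infty(0,T;L^2)$.

{\rm(ii)} For every $\e\in(0,1]$, system \eqref{ANS}, \eqref{BC} has a unique strong solution on $[0,T]$ with data $(u_0,w_0)$, and
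\[
\sup_{t\in[0,T]}\|(u^\e-u,\ \e w^\e-\e w)\|_{L^2\cap L^\infty(\mathcal S)}\le C\e^2 .
\]
\end{theorem}

\begin{theorem}\label{thmG}
Suppose that at least one wall is of type {\rm(D)}. Then the statement of Theorem \ref{thmS} holds for every $\tau_0>0$.
\end{theorem}

\begin{theorem}\label{thmO}
Suppose that at least one wall is of type {\rm(D)}, and let $U(z)$ be any smooth admissible profile. There are $c>0$ and $\xi_n\in\mathbb Z^2$, $|\xi_n|\to\infty$, such that the system
\begin{equation}\label{LHNS}
\pa_tu+U\cdot\na u+wU'-\pa_z^2u+\na p=0,\qquad\pa_zp=0,\qquad\dv u+\pa_zw=0,
\end{equation}
with the homogeneous boundary conditions, has nonzero smooth solutions $e^{\la_nt+i\xi_n\cdot x}u_n(z)$ with $\Re\la_n\ge c|\xi_n|^{2/3}$.
\end{theorem}

Hence \eqref{LHNS} is ill-posed in every Gevrey class of index larger than $\frac32$. The threshold predicted in \cite{GMV} is thus the correct one in three dimensions, the ill-posedness being understood at the linear level. The construction uses both horizontal directions and says nothing about the two-dimensional problem.

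\begin{remark}[Examples]
Admissibility is open in $C^3$ (Lemma \ref{open}) and is preserved by $U\mapsto AU+\mathbf b$, $A\in GL_2(\mathbb R)$, so it involves no smallness. If $U'(z)\wedge U''(z')\ne0$ for all $z,z'$, every projection with an inflection point is monotone. Such a profile is admissible if $U'''=\mu U'$ with $\mu>-\pi^2$, since the potential in \eqref{RS} then equals $\mu$. Every short arc $U(z)=\gamma(hz)$, $h\ll1$, of a smooth regular curve with nonzero curvature is also admissible, since the potential is $O(h^2)$. The Ekman spiral is such a curve.

The simplest example is the skewed Couette--Poiseuille flow $U_s=z\mathbf c+\frac12z(1-z)\mathbf g$, $\mathbf c\wedge\mathbf g\ne0$. It is a steady solution for each choice of walls, with $\mathbf c_j$ read off from $U_s$. Take $f_1,h_1,f_2,h_2\in C_c^\infty(0,1)$ orthonormal and orthogonal to $1,z,z^2$, and arbitrary real $\theta_l(x)$ of the required regularity. Then
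\[
u_0=U_s+\sum_{l=1,2}\mathbf a_l\big(f_l(z)\cos\theta_l(x)+h_l(z)\sin\theta_l(x)\big)
\]
satisfies \eqref{adm} for small $\mathbf a_l\in\mathbb R^2$. It satisfies \eqref{comp} because $\int_0^1u_0\,dz$ and $\int_0^1u_0\otimes u_0\,dz$ are constant, so that $u_1=0$ near the walls.
\end{remark}

\begin{remark}[Scope]
Some projection of an admissible profile must be of type (b), because $e\cdot U''(0)=0$ for some $e$. Two walls at rest, or a stress-free wall, are therefore not covered. The loss of eight horizontal derivatives between data and solution has not been optimized. Turning of the velocity has the opposite effect for the three-dimensional Prandtl equations, where it causes linear ill-posedness in Sobolev spaces \cite{LWY}.
\end{remark}

\subsection{Sketch of the proof}
\begin{enumerate}
\item {\bf Reduction to one linear estimate.} Theorems \ref{thmS} and \ref{thmG} follow from a space-time estimate for the linearized system which loses no derivative and is uniform in $\e$ (Sections 3 and 4).

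\item {\bf The two vorticities.} With $\cL$ the transport-diffusion operator of the background $U$, the quantities $q=\Delta_\e w$ and $\zeta=\na\wedge u$ satisfy
\[
\cL q-\pa_z^2U\cdot\na w=\cdots,\qquad\cL\zeta-\pa_zU\wedge\na w=\cdots .
\]
The remaining terms lose a vertical derivative, which the viscosity absorbs (Section 5).

\item {\bf Frozen profiles.} In directions of type (a) we use the hydrostatic cancellation of \cite{Gr,MW1}. In directions of type (b) we prove a resolvent estimate in which $w$ gains half a horizontal derivative. This gain controls the source of $\zeta$ (Section 6).

\item {\bf No-slip walls.} We use the boundary corrector of \cite{GMM,WW}, which becomes short for frozen profiles. Variable coefficients are recovered by cutting frequency space into boxes of size $|\xi|^{2/5}$ (Section 7).

\item {\bf Sobolev estimates.} In directions of type (a) the damping is too weak to freeze coefficients. We use a pseudodifferential symmetrizer instead, and subtract a multiple of $q$ from $\zeta$ to cancel its source, in the spirit of \cite{AWXY,MW2}. Since $q$ and $\zeta$ obey different boundary conditions, this costs $\frac15$ of a derivative. Hypoellipticity returns $\frac14$ (Section 8).

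\item {\bf Optimality.} In some direction the velocities at the two walls have equal projections. We find growing modes at an angle of order $|\xi|^{-1/3}$ from it (Section 9). Related long waves in plane Poiseuille--Couette flow were studied formally and numerically by Cowley and Smith \cite{CS}.
\end{enumerate}

\subsection{Notations}\

\noindent- $a\wedge b=a_1b_2-a_2b_1$, $\ \na_\kappa=(\kappa\na,\pa_z)$, and $\|\cdot\|$ is the $L^2$ norm on $\mathcal S$ or on $(0,1)$.

\noindent- $w[u]=-\int_0^z\dv u$ and $B(u,u')=u\cdot\na u'+w[u]\pa_zu'$.

\noindent- $\varphi(z)$ is the square root of the distance to the (D) walls, and $\varphi=1$ if there is none.

\noindent- $L^pX=L^p(0,T;X)$, and always $T\le1$.

\section{Gevrey norms and preliminary lemmas}
We treat the two theorems together. Put
\[
\Phi(t,\xi)=(\tau_0-Kt)\langle\xi\rangle^{2/3},\qquad KT\le\tau_0/2,
\]
where $K=0$ if $\tau_0=0$, and $K\ge1$ is chosen later if $\tau_0>0$. We write $X^{r,j}=X^{r,j}_{\tau_0-Kt}$, $X^r=X^{r,0}$, and $|f|_r=\|e^\Phi f\|_{H^r(\mathbb T^2)}$. Constants $C$ do not depend on $K$, $T$, $\e$, or the parameter $\kappa$ below.

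\begin{lemma}\label{prod}
For $r\ge0$ and $n=r+|\gamma|+|\gamma'|$ we have $|\pa_x^\gamma f\,\pa_x^{\gamma'}h|_r\le C(|f|_n|h|_2+|f|_2|h|_n)$. For $r\ge3$ and $j=1,2$,
\begin{align*}
\|B(u,u')\|_{X^r}&\le C\|u\|_{X^{r+1}}\|u'\|_{X^{3,1}}+C\|u\|_{X^{3,1}}\big(\|u'\|_{X^{r+1}}+\|\pa_zu'\|_{X^r}\big),\\
\|B(u,u)\|_{X^{r,j}}&\le C\|u\|_{X^{r+1,j}}\|u\|_{X^{r,j+1}}.
\end{align*}
\end{lemma}
\begin{proof}
The first bound follows from the subadditivity of $\Phi$ and Young's inequality. For the others use also $H^1_z\subset L^\infty_z$ and $\sup_z|w[u]|_r\le C\|u\|_{X^{r+1}}$.
\end{proof}

Let $\rho\in\{\frac25,\frac35\}$. Cutting each annulus $|\xi|\sim2^l$ into squares of side $\sim2^{l\rho}$, we obtain points $\xi_n$ and smooth real functions $\chi_n$ with boundedly overlapping supports and $\sum\chi_n^2=1$. On the support of $\chi_n$ we have $\langle\xi\rangle\sim\langle\xi_n\rangle$, $|\xi-\xi_n|\le C\langle\xi_n\rangle^\rho$ and $|\na\chi_n|\le C\langle\xi_n\rangle^{-\rho}$. Set $A_n=\chi_n(D)e^\Phi$.

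\begin{lemma}\label{com}
Let $|a|,|b|\le1$. Let $\nu=\frac13$ if $\tau_0>0$, and $\nu=\rho$ if $\tau_0=0$. Then
\[
\sum_n\langle\xi_n\rangle^{2a}\|[A_n,h]f\|_{L^2_x}^2+\big\|\D^{a-b}[\D^be^\Phi,h]f\big\|_{L^2_x}^2\le C|\na h|_6^2\,|f|_{a-\nu}^2 .
\]
\end{lemma}
\begin{proof}
The $\ell^2_n$ norm of $\langle\xi_n\rangle^a(A_n(\xi)-A_n(\eta))$ vanishes for $\xi=\eta$, and is at most
\[
C\langle\xi-\eta\rangle^4e^{\Phi(\xi-\eta)}\langle\eta\rangle^{a-\nu}e^{\Phi(\eta)} .
\]
For $|\xi-\eta|\le\langle\eta\rangle/2$ this follows from the mean value theorem and $|\na_\xi\Phi|\le C\langle\xi\rangle^{-1/3}$. Otherwise it follows from the triangle inequality. The kernel of the second commutator obeys the same bound. Minkowski's and Young's inequalities conclude the proof.
\end{proof}

For $0\le\e\le\kappa\le1$, consider the Stokes system with the homogeneous boundary conditions
\begin{equation}\label{St}
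(\pa_t-\Delta_\kappa)u+\na p=G,\qquad\e^2(\pa_t-\Delta_\kappa)w+\pa_zp=\e G_3,\qquad\dv u+\pa_zw=0.
\end{equation}
Write $v=(u,\e w)$ and $\mathbf G=(G,G_3)$.

\begin{lemma}\label{stokes}
The solution of \eqref{St} satisfies
\begin{gather}
\tfrac12\tfrac d{dt}\|v\|_{X^r}^2+\|\na_\kappa v\|_{X^r}^2\le\|\mathbf G\|_{X^r}\|v\|_{X^r},\label{St1}\\
\|(v,\na_\kappa v)\|_{L^\infty X^r}+\|\pa_tv\|_{L^2X^r}\le C\|(v,\na_\kappa v)(0)\|_{X^r}+C\|\mathbf G\|_{L^2X^r}.\label{St2}
\end{gather}
\end{lemma}
\begin{proof}
Test each Fourier mode with $v$ and with $\pa_tv$; the pressure drops out. This gives the unweighted estimates on every interval $[0,t]$. The weight $e^{2\Phi}$ is nonincreasing in time, hence a positive superposition of indicator functions of such intervals, and the weighted estimates follow.
\end{proof}

When the right side of \eqref{St2} is finite, Stokes regularity also gives $\pa_z^2v\in L^2X^r$. We use this only qualitatively.

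\begin{lemma}\label{open}
Types {\rm(a)} and {\rm(b)} are open in $C^3$, and so is admissibility. If $\cK\subset C^3$ is a compact set of admissible profiles, there are compact sets $\cP_a,\cP_b$ of functions of types {\rm(a)}, {\rm(b)} such that every subset of $\{e\cdot U:|e|=1,\ U\in\cK\}$ of sufficiently small diameter lies in one of them.
\end{lemma}
\begin{proof}
Only the openness of (b) needs an argument. Let $V_n\to V$ in $C^3$ with $V$ of type (b), and let $V_n''(z_n)=0$, $z_n\to z_*$. The potential $V_n''/(V_n-V_n(z_n))$ is the quotient of the means of $V_n'''$ and $V_n'$ between $z_n$ and $z$. It converges uniformly, so the lowest eigenvalue of \eqref{RS} converges to a positive number. The other assertions follow by compactness and Lebesgue's number lemma.
\end{proof}

\section{The linearized system and the key a priori estimate}
Let $(U,W)$ be a real divergence-free field satisfying the boundary conditions. Assume that on $[0,T]$
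\begin{equation}\label{bg}
U(t,x,\cdot)\in\cK,\qquad\|U\|_{X^{s_*,4}}+\|\pa_tU\|_{X^{s_*,2}}\le M,
\end{equation}
where $\cK\subset C^3$ is a compact set of admissible profiles. By interpolation, the map $(t,x)\mapsto U(t,x,\cdot)\in C^3$ is H\"older continuous with a constant depending only on $M$. For $0\le\e\le\kappa\le1$ put $\cL=\pa_t+U\cdot\na-\Delta_\kappa$ and consider
\begin{equation}\label{lin}
\left\{\begin{aligned}
&(\cL+W\pa_z)u+w\pa_zU+\na p=F,\\
&\e^2(\cL+W\pa_z)w+\pa_zp=\e F_3,\qquad\dv u+\pa_zw=0,
\end{aligned}\right.
\end{equation}
with zero initial data and the homogeneous boundary conditions. Again $v=(u,\e w)$ and $\bF=(F,F_3)$.

\begin{proposition}\label{key}
Let $\cK$, $M$ and $\eta>0$ be given. For every sufficiently large $K$ if $\tau_0>0$, and for $K=0$ if $\tau_0=0$ and both walls are of type {\rm(N)}, there is $T_0>0$ with the following property. If $T\le T_0$, $0\le\e\le\kappa\le1$ and \eqref{bg} holds, then every solution of \eqref{lin} with $v,\pa_tv,\pa_z^2v\in L^2X^3$ satisfies
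\[
\|v\|_{L^2X^1}\le\eta\|\bF\|_{L^2X^1}.
\]
\end{proposition}

Sections 5--8 are devoted to this proposition. We first deduce the nonlinear theorems from it.

\section{Proof of Theorems \ref{thmS} and \ref{thmG}}
\subsection{The hydrostatic system}
Let $m=s+5$. For $0<\kappa\le1$ we look for $u=u_0+v$ solving
\begin{equation}\label{reg}
(\pa_t-\Delta_\kappa)v+\na p=\pa_z^2u_0+\mathbf g-B(u,u),\qquad\pa_zp=0,\qquad v(0)=0,
\end{equation}
with the homogeneous boundary conditions for $(v,w[v])$. For fixed $\kappa$ this problem is semilinear. By Lemma \ref{prod} and \eqref{St2}, a contraction argument gives a solution, continuous with values in $X^{m+3}\cap X^{m+2,1}$, which persists as long as $\|v\|_{X^{3,1}}$ is bounded. Moreover $\pa_tv(0)=u_1$ lies in the domain of the Stokes operator by \eqref{comp}, so the time differentiations below are justified by difference quotients. We work on an interval $[0,T]$ on which
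\begin{equation}\label{boot}
\|v\|_{X^{m-1,1}}\le1 .
\end{equation}

\underline{Vertical regularity.} All bounds in this step depend only on $\mathbf g$ and the norm of $u_0$. Write $\dot u=\pa_tu$. Estimate \eqref{St2} bounds $\dot u$ in $L^2X^{m-2}$. Next, $\dot u$ solves \eqref{St} with data $u_1$ and force $-B(u,\dot u)-B(\dot u,u)$. The $X^{m-3}$ norm of this force is at most $C(\|\dot u\|_{X^{m-2}}+\|\pa_z\dot u\|_{X^{m-3}})$. Hence \eqref{St2} and Gronwall's lemma bound $\dot u$ in $L^\infty X^{m-3,1}$ and $\ddot u$ in $L^2X^{m-3}$. Finally, $\ddot u$ solves \eqref{St} with data bounded in $X^{m-4}$, and with a force whose $X^{m-4}$ norm is at most $C(1+\|\ddot u\|_{X^{m-3}}+\|\pa_z\ddot u\|_{X^{m-4}})$. By \eqref{St1}, $\ddot u$ is bounded in $L^\infty X^{m-4}$.

If $\pa_z^2y-\na p=J$ and $\pa_zp=0$, testing with a fixed bump function of $z$ bounds $\na p$, and so
\[
\|y\|_{X^{r,j+2}}\le C(\|J\|_{X^{r,j}}+\|y\|_{X^r}).
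\]
Apply this to $y=u$, $J=\dot u+B(u,u)-\kappa^2\Delta v-\mathbf g$, and to their time derivatives. With Lemma \ref{prod} we bound successively $u$ in $X^{m-3,2}$, $u$ in $X^{m-3,3}$, $\dot u$ in $X^{m-5,2}$ and $u$ in $X^{m-5,4}$. Thus
\begin{equation}\label{Mb}
\|u\|_{X^{s,4}}+\|\pa_tu\|_{X^{s,2}}\le M .
\end{equation}
Let $\cK$ consist of the profiles of $H^4$ norm at most $CM$ that lie in a small closed $C^3$ neighbourhood of $\{u_0(x,\cdot):x\in\mathbb T^2\}$. It is compact, and its elements are admissible by Lemma \ref{open}. For small $T$, condition \eqref{bg} holds with $U=u$.

\underline{Horizontal regularity.} Let $E=T^{1/2}+\|v\|_{L^2X^m}$. Lemma \ref{prod} and \eqref{St2} give, for small $T$,
\begin{equation}\label{E1}
\|v\|_{L^\infty X^{m-1,1}}\le CE .
\end{equation}
For $|\beta|=m-1$, the function $\pa_x^\beta v$ solves \eqref{lin} with $\e=0$, $U=u$ and
\[
F=\pa_x^\beta\pa_z^2u_0-B(u,\pa_x^\beta u_0)-w[\pa_x^\beta u_0]\pa_zu-\pa_x^\beta u\cdot\na u-\sum_{0<\gamma<\beta}\binom\beta\gamma B(\pa_x^\gamma u,\pa_x^{\beta-\gamma}u).
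\]
In the last two terms each factor carries at least one horizontal derivative. The first bound of Lemma \ref{prod} gives $\|F\|_{X^1}\le C(1+\|v\|_{X^m})$. Proposition \ref{key} then yields $E\le CT^{1/2}+C\eta E$. Fix $\eta$ small, and then $K$ and $T_0$. We get $E\le CT^{1/2}$, so \eqref{E1} improves \eqref{boot} for a small $T$ independent of $\kappa$. By continuity \eqref{Mb} holds on this interval. Letting $\kappa\to0$ along a subsequence gives a solution of \eqref{HNS} satisfying \eqref{Mb}, with profiles in $\cK$.

\underline{Uniqueness and dependence on the data.} Let $u,u'$ be two solutions, $U=\frac12(u+u')$, $d_0=u_0-u_0'$ and $d=u-u'-d_0$. Then $d$ solves \eqref{lin} with $\e=\kappa=0$ and
\[
F=-d\cdot\na U+\pa_z^2d_0-B(U,d_0)-B(d_0,U).
\]
If $d_0$ and $T$ are small, $U$ satisfies \eqref{bg} with $\tau_0/2$ in place of $\tau_0$, for suitable $\cK$ and $M$. Proposition \ref{key} and \eqref{St2} give $\|d\|_{L^\infty X^0}\le C\|d_0\|_{X^{2,2}_{\tau_0}}$. This proves the Lipschitz dependence and local uniqueness. The argument can be restarted at any time up to which the two solutions agree, which proves (i).

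\subsection{The hydrostatic limit}
Let $\varpi=\int_0^z(\pa_tw+u\cdot\na w+w\pa_zw-\Delta_\e w)\,dz'$, which is bounded in $X^{s-4}$. Write
\[
u^\e=u+u^R,\qquad w^\e=w+w^R,\qquad p^\e=p-\e^2\varpi+p^R,\qquad v=(u^R,\e w^R).
\]
Then $v$ solves \eqref{lin} with $\kappa=\e$, $(U,W)=(u,w)$ and
\[
\bF=\e^2(\Delta u+\na\varpi,\,0)-\big(u^R\cdot\na u,\ \e u^R\cdot\na w+\e w^R\pa_zw\big)-B(u^R,v).
\]
As before, a solution exists in $X^7\cap X^{6,1}$ as long as $\|v\|_{X^{3,1}}$ is bounded. Assume $\|v\|_{X^{3,1}}\le\e^2$ on $[0,T]$, and set
\[
E=\e^2T^{1/2}+\|v\|_{L^2X^4},\qquad E_1=\|v\|_{L^2X^5}+\|\pa_zv\|_{L^2X^4}.
\]
Lemma \ref{prod} gives $\|\bF\|_{L^2X^4}\le C(E+\e^2E_1)$. Viewed as a Stokes system, the equation has a force bounded by $C(E+E_1)$ in $L^2X^4$. So \eqref{St1} gives $\e^2E_1^2\le C(E+E_1)E$, whence $\e^2E_1\le CE$ and $\|\bF\|_{L^2X^4}\le CE$. By \eqref{St2}, $\|v\|_{L^\infty X^{3,1}}\le CE$ for small $T$.

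Apply Proposition \ref{key} to $\pa_x^\beta v$, $|\beta|\le3$. The commutators are bounded in $X^1$ by $C(\|v\|_{X^4}+\|\pa_zv\|_{X^3})$, so that $\|v\|_{L^2X^4}\le C\eta E$. Choose $\eta$ small. This may increase $K$, which preserves \eqref{Mb}. We obtain
\[
\|v\|_{L^\infty X^{3,1}}\le C\e^2T^{1/2}\le\tfrac12\e^2
\]
for a small $T$ independent of $\e$, which closes the continuity argument. Since $X^{3,1}\subset L^\infty$ and strong solutions of the Navier--Stokes equations are unique, (ii) follows. \qed

\section{The proof of Proposition \ref{key}}
From now on constants may depend on $\cK$ and $M$. Set
\[
q=\Delta_\e w,\qquad\zeta=\na\wedge u,\qquad Z=\|\bF\|_{L^2X^1}+\|v\|_{L^2X^1}+\|\varphi q\|_{L^2X^0}.
\]
On a (D) wall we have $w=\pa_zw=\zeta=0$. On an (N) wall we have $w=q=\pa_z\zeta=0$. Hardy's inequality gives
\begin{equation}\label{hardy}
\|\na_\e w\|_{X^r}\le C\|\varphi q\|_{X^r}.
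\end{equation}
System \eqref{lin} is a Stokes system with a force bounded in $L^2X^0$ by $C(Z+\|\pa_zv\|_{L^2X^0})$. Since $q=-\dv\pa_zu+\e^2\Delta w$, estimate \eqref{St2} gives, for small $T$,
\begin{equation}\label{low}
\|(v,\na_\kappa v)\|_{L^\infty X^0}\le CZ,\qquad\|(q,\zeta)\|_{L^2X^{-1}}\le CT^{1/2}Z .
\end{equation}

Apply $\pa_z\dv$ to the first equation of \eqref{lin} and $\Delta$ to the second, and subtract. Take also the curl of the first equation. This gives
\begin{equation}\label{qz}
\cL q-\pa_z^2U\cdot\na w=f,\qquad\cL\zeta-\pa_zU\wedge\na w=f',
\end{equation}
where, with summation over horizontal indices,
\begin{align*}
f={}&\pa_z\big(\pa_iU_j\pa_ju_i+\na W\cdot\pa_zu+w\dv\pa_zU-\dv F-Wq\big)+\e\Delta F_3\\
&+\e^2\big(\pa_zW\Delta w-2\na W\cdot\na\pa_zw-\Delta W\pa_zw-[\Delta,U\cdot\na]w\big),\\
f'={}&\na\wedge F-\na U_j\wedge\pa_ju-\na W\wedge\pa_zu-w\,\na\wedge\pa_zU-W\pa_z\zeta .
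\end{align*}
Let $\cV$ be the space with norm $(\|\theta\|^2+\|\na_\kappa\theta\|^2)^{1/2}$, and let $\cV_0$ be the subspace of functions vanishing on both walls. We denote by $\|f\|_{\cV'}$ and $\|f\|_{\cV_0'}$ the dual norms of $e^\Phi f$. From \eqref{low}, $\pa_zw=-\dv u$, $\e\le\kappa$ and $W|_{z=0,1}=0$ we obtain
\begin{equation}\label{ff}
\|f\|_{L^2\cV_0'}+\|f'\|_{L^2\cV'}\le CZ .
\end{equation}
The two propositions below are proved in Sections 7 and 8.

\begin{proposition}\label{propG}
If $\tau_0>0$, $K$ is large and $T$ is small, then
\[
\|(\varphi q,\zeta)\|_{L^2X^0}\le(CK^{-1/2}+C_KT^{1/2})Z.
\]
\end{proposition}

\begin{proposition}\label{propS}
If $\tau_0=0$, both walls are of type {\rm(N)} and $T$ is small, then
\[
\|(q,\zeta)\|_{L^2X^0}\le CT^{1/42}Z.
\]
\end{proposition}

By \eqref{hardy}, $\|v\|_{X^1}\le C(\|\varphi q\|_{X^0}+\|\zeta\|_{X^0}+\|v\|_{X^0})$. Together with \eqref{low}, these propositions therefore give
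\[
\|v\|_{L^2X^1}+\|\varphi q\|_{L^2X^0}\le\frac{\eta}{1+\eta}Z
\]
once $K$ and then $T_0$ are chosen. This proves Proposition \ref{key}. \qed

\section{Vorticity estimates for frozen profiles}
In this section functions depend only on $z$. Let $k\ge1$, $\alpha\ge0$, $\Re\la\ge0$, and
\[
L=\la+ikV-\pa_z^2,\qquad c=-\Im\la/k,\qquad\Gamma=\Re\la+k^{2\sigma},\qquad\|b\|_\Gamma^2=\Gamma\|b\|^2+\|b'\|^2 .
\]
Unless stated otherwise $\sigma=\frac13$. The dual norm of $\|\cdot\|_\Gamma$ is denoted by $\|\cdot\|_*$. It is taken over $H^1_0$, except for Neumann problems, which are understood weakly with test functions in $H^1$. We write $\psi=G_\alpha\om$ for the solution of $\psi''-\alpha^2\psi=\om$, $\psi(0)=\psi(1)=0$, and study
\begin{equation}\label{OS}
L\om-ikV''\psi=f,\qquad\psi=G_\alpha\om .
\end{equation}
All constants, and the threshold in ``$k$ large'', are uniform in $\la$, in $\alpha$, and in $V\in\cP_a\cup\cP_b$.

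The first lemma is the standard enhanced dissipation estimate, with the proof of \cite{CG}.

\begin{lemma}\label{ed}
Let $j\in\{1,2\}$, $|V^{(j)}|\ge c_0>0$ and $\sigma=\frac1{j+2}$. For large $k$, the operator $L$ with Dirichlet or Neumann conditions is invertible, and $\|b\|_\Gamma\le C\|Lb\|_*$.
\end{lemma}
\begin{proof}
Put $A=\|Lb\|_*\|b\|_\Gamma$. Testing with $b$ gives $\Re\la\|b\|^2+\|b'\|^2\le A$. The set $E=\{|V-c|\le k^{2\sigma-1}\}$ consists of at most two intervals of length $O(k^{-\sigma})$. Test with $\chi b$, where $\chi=\operatorname{sign}(V-c)\min\{1,k^\sigma\operatorname{dist}(z,E)\}$, and take the imaginary part. We get
\[
k^{2\sigma}\int_{|\chi|=1}|b|^2\le CA+k^\sigma\|b\|\|b'\| .
\]
The set $\{|\chi|<1\}$ has measure $O(k^{-\sigma})$, and $\|b\|_\infty^2\le\|b\|^2+2\|b\|\|b'\|$. Hence $k^{2\sigma}\|b\|^2\le CA$ for large $k$. Invertibility follows from the Fredholm alternative.
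\end{proof}

\begin{lemma}\label{typea}
Let $V\in\cP_a$ and $\Re\la\ge\theta k^{2/3}$ with $\theta>0$. For $k\ge k_0(\theta)$, every solution $\om\in H^1_0$ of \eqref{OS} satisfies $\|\om\|_\Gamma\le C_\theta\|f\|_*$.
\end{lemma}
\begin{proof}
Test with $\om/V''$ and take the real part. Since $\langle\psi,\om\rangle$ is real, we find
$\Re\la\|\om\|^2+\|\om'\|^2\le C\|f\|_*\|\om\|_\Gamma+C\|\om\|\|\om'\|$.
\end{proof}

The next estimate is close to those of \cite{CWZ,AH}, but we need it for all $\alpha\ge0$ and uniformly in the profile. We use a compactness argument of the kind found in \cite{WZZ,CWZ}.

\begin{lemma}\label{typeb}
Let $V\in\cP_b$. For large $k$, every solution $\om\in H^1_0$ of \eqref{OS} satisfies
\[
\cN(\om):=\|\om\|_\Gamma+k^{1/2}\|\om\|_{H^{-1}}\le C\|f\|_* .
\]
\end{lemma}
\begin{proof}
\underline{Step 1: the operator $L$.} Let $\delta=\Gamma/k\ge k^{-1/3}$. For $g\in H^1_0$ put
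\[
\om_g=\frac g{V-c-i\delta},\qquad I(g)=\int_0^1\frac{\delta|g|^2}{(V-c)^2+\delta^2}\,dz\le C\|g\|_\infty^2 .
\]
A direct computation, using $k^{-1}\le\delta^3$, gives
\begin{equation}\label{omg}
k^{-1}\|\om_g\|_\Gamma^2\le CI(g)+Ck^{-1/3}\|g'\|^2,\qquad L\om_g=ikg-k^{2/3}\om_g-\om_g'' .
\end{equation}
By Lemma \ref{ed}, $\|L^{-1}g\|_\Gamma\le Ck^{-1}\|\om_g\|_\Gamma\le Ck^{-1/2}\|g\|_{H^1}$. The adjoint of $L$ is its complex conjugate, so duality gives $\cN(L^{-1}f)\le C\|f\|_*$. For a solution of \eqref{OS} and $g=V''\psi$ we deduce
\begin{equation}\label{near}
\cN(\om-\om_g)\le C(\|f\|_*+\|\om_g\|_\Gamma).
\end{equation}
Let $z_*$ minimize $|V-c|$ on $[0,1]$, so that $|V-c|\ge|z-z_*|/C$. Write
\begin{equation}\label{split}
\om_g=\frac{g-g(z_*)}{V-c-i\delta}+\frac{g(z_*)}{V-c-i\delta}.
\end{equation}
The first term is bounded in $L^1$ by $C\|g\|_{C^{1/4}}$. The second vanishes unless $c=V(z_*)$, and is bounded in $H^{-1}$ by $C|g(z_*)|$. For $\delta\le1$ this is seen by integrating by parts, as $\log(V-c-i\delta)$ is bounded in $L^2$. So $\|\om_g\|_{H^{-1}}\le C\|g\|_{C^{1/4}}$.

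\underline{Step 2: bad sequences.} Call a sequence of solutions \emph{bad} if $k_n\to\infty$, $\cN(\om_n)=k_n^{1/2}$ and $\|f_n\|_*=o(k_n^{1/2})$. We must show that none exists. Along a bad sequence $\|\psi_n'\|+\alpha_n\|\psi_n\|\le C$. After extraction, $V_n\to V$ in $C^3$, and $\psi_n\to\psi$ weakly in $H^1_0$ and strongly in $C^{1/4}$. By \eqref{omg} and \eqref{near},
\[
1\le CI(g_n)^{1/2}+\|\om_{g_n}\|_{H^{-1}}+o(1).
\]
Hence $\psi\neq0$, and $\alpha_n,c_n,\delta_n$ are bounded. We may assume that they converge to $\alpha,c,\delta$, and that the minimum points $z_n$ converge to $z_*$. Dividing \eqref{OS} by $ik_n$, we obtain in the limit
\begin{equation}\label{Ray}
(V-c-i\delta)(\psi''-\alpha^2\psi)=V''\psi .
\end{equation}

\underline{Step 3: $\delta>0$.} Suppose $\delta=0$. We claim that $g=V''\psi$ vanishes at $z_*$. If not, then $0<z_*<1$ and $c=V(z_*)$. Choose $0\le\chi\in C_c^\infty(0,1)$, equal to $1$ near $z_*$, with $V''\ne0$ on its support. Testing \eqref{OS} with $\chi\om_n/V_n''$ gives
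\begin{equation}\label{ens}
\frac1{k_n}\int\frac\chi{V_n''}\big(\Re\la_n|\om_n|^2+|\om_n'|^2\big)=\Im\int\chi'\psi_n\overline{\psi_n'}+o(1)\longrightarrow\Im\int\chi'\psi\overline{\psi'}=0 .
\end{equation}
The limit vanishes because on each side of $z_*$ the function $\psi$ solves a real equation and is zero at the wall.

Next test \eqref{OS} with $h_n=\ell^{-1}h((z-z_n)/\ell)$, where $h\in C_c^\infty$, $\int h=1$ and $\ell=\theta\delta_n$ with $\theta>0$ fixed. Omitting the index $n$ on the right,
\[
\int g_nh_n=\int(V-c)\om h-\frac ik\int(\Re\la\,\om h+\om'h')+\frac ik\langle f,h\rangle .
\]
Since $\|\om_n\|\le\delta_n^{-1/2}$, the first term is at most $C\theta^{1/2}$. Since $\|h_n\|_\Gamma\le C_\theta k_n^{1/2}$, the other two tend to zero, by \eqref{ens} and the assumption on $f_n$. Thus $|g(z_*)|\le C\theta^{1/2}$ for all $\theta$, which proves the claim.

It follows that $I(g_n)\to0$, so $\om_n-\om_{g_n}\to0$ in $H^{-1}$ by \eqref{near}. In \eqref{split} the second term tends to zero and the first converges in $L^1$. Therefore $\psi''-\alpha^2\psi=V''\psi/(V-c)$ on all of $(0,1)$, and
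\[
\int_0^1\Big(|\psi'|^2+\frac{V''}{V-c}|\psi|^2\Big)\le0 .
\]
If $V(z_*)=c$ and $V''(z_*)=0$, this contradicts \eqref{RS}. Otherwise $\psi$ vanishes at any zero of $V-c$, and the integral equals $\int|\psi'-V'\psi/(V-c)|^2$. Then $\psi/(V-c)$ is constant on each component of $\{V\ne c\}$. Each component contains a wall, so $\psi=0$. This contradiction shows that $\delta>0$.

\underline{Step 4: conclusion.} For the limit profile $V$, let $\mathcal A$ be the set of $\alpha\ge0$ for which \eqref{Ray} has a solution $0\ne\psi\in H^1_0$ with some $c\in\mathbb R$, $\delta>0$. It is nonempty by Step 3. It is open in $[0,\infty)$ by Hurwitz's theorem, the eigenvalues being the zeros of a nontrivial holomorphic function.

Take $\alpha_n\in\mathcal A$ tending to $\sup\mathcal A\le\infty$, with modes $\psi_n$. Then $\om_n=\psi_n''-\alpha_n^2\psi_n\in H^1_0$ solves \eqref{OS} for every $k$, with $\la=-ik(c_n+i\delta_n)$ and $f=-\om_n''$. Choosing $k_n$ large enough and normalizing, we get a bad sequence. By Steps 2 and 3, $\sup\mathcal A$ is finite and belongs to $\mathcal A$. This contradicts openness.
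\end{proof}

\section{Construction of the boundary corrector: Proof of Proposition \ref{propG}}
\subsection{The corrector for a frozen profile}
The splitting into a Stokes part, a transport part and a remainder is taken from \cite{GMM,WW}.

\begin{lemma}\label{noslip}
There is $K_0$ such that the following holds for $V\in\cP_a\cup\cP_b$, large $k$, and $\Re\la\ge\max\{K_0k^{2/3},\alpha^2\}$. If $\om\in H^1$ solves \eqref{OS}, with $\om=0$ on the {\rm(N)} walls and $\psi'(j)=h_j$ on the {\rm(D)} walls, then
\[
\|\varphi\om\|\le C(\Gamma^{-1/2}\|f\|_*+|h|).
\]
\end{lemma}
\begin{proof}
Put $\Lambda=\Re\la$. By Lemmas \ref{typea} and \ref{typeb}, equation \eqref{OS} has a unique solution $\mathcal Rf\in H^1_0$, and $\|\mathcal Rf\|_\Gamma\le C\|f\|_*$. Suppose that $z=0$ is a (D) wall. Let
\[
\mu=(\la+ikV(0))^{1/2},\qquad\om_S=\mu\frac{\sinh\mu(1-z)}{\sinh\mu}.
\]
Note that $\alpha\le\Lambda^{1/2}\le\Re\mu\le|\mu|\le2\Re\mu$. Let $\om_T\in H^1_0$ solve $L\om_T=-ik(V-V(0))\om_S$, so that $L(\om_S+\om_T)=0$. Kato's inequality gives $(\Lambda-\pa_z^2)|\om_T|\le Cke^{-\sqrt\Lambda z/2}$, and the maximum principle yields
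\[
|\om_T|\le Ck\Lambda^{-1}e^{-\sqrt\Lambda z/2}.
\]
Hence $\|G_\alpha(\om_S+\om_T)\|_\infty\le\|z(\om_S+\om_T)\|_{L^1}\le C\Lambda^{-1/2}$. The remainder $\om_R=\mathcal R\big(ikV''G_\alpha(\om_S+\om_T)\big)$ therefore satisfies $\|\om_R\|\le Ck\Lambda^{-3/2}$. The sum $\Omega^0=\om_S+\om_T+\om_R$ solves \eqref{OS} with $f=0$, and
\[
\Omega^0(0)=\mu,\qquad\Omega^0(1)=0,\qquad\|\varphi\Omega^0\|\le C,\qquad\|\Omega^0-\om_S\|_{L^1}\le CK_0^{-3/2}.
\]
For any $\om$ we have
\begin{equation}\label{tr}
(G_\alpha\om)'(0)=-\int_0^1\frac{\sinh\alpha(1-z)}{\sinh\alpha}\,\om,\qquad(G_\alpha\om)'(1)=\int_0^1\frac{\sinh\alpha z}{\sinh\alpha}\,\om .
\end{equation}
The first kernel is $e^{-\alpha z}+O(z)$ and the second is $O(z)$. So the wall derivatives of $G_\alpha\Omega^0$ are $(-\frac\mu{\mu+\alpha},0)+O(K_0^{-1/2})$, and $\frac12\le|\frac\mu{\mu+\alpha}|\le1$.

If $z=1$ is a (D) wall, construct $\Omega^1$ in the same way. Comparing wall values shows that $\om=\mathcal Rf+\sum a_j\Omega^j$, the sum running over the (D) walls. For large $K_0$, the conditions $\psi'(j)=h_j$ give $|a|\le C(|h|+\|\mathcal Rf\|)$, and the lemma follows.
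\end{proof}

\subsection{Variable coefficients}
The boundary value problems of Lemmas \ref{ed}, \ref{typeb} and \ref{noslip} have index zero. Their solution operators are therefore bounded holomorphic functions of $\la$ in any half-plane $\Re\la\ge\Lambda$ where the lemmas apply. The bounds remain true if $\Gamma$ is kept at its value for $\Re\la=\Lambda$. By the Paley--Wiener theorem, such a function defines a bounded causal operator on $L^2_t$. Consequently the three estimates hold in $L^2(0,T)$, with $\la$ replaced by $\pa_t+\Lambda$, for functions vanishing at $t=0$. We call these their \emph{evolution forms}.

For a unit vector $e_0$ and small $d>0$, let $\mathcal C_d=\{\xi\ne0:|\xi/|\xi|-e_0|\le d\}$. The next lemma uses \eqref{bg} and the constancy of $U$ on the (D) walls, but not incompressibility of the background.

\begin{lemma}\label{var}
Let $q=\Delta_\e w$ solve the first equation of \eqref{qz}, with zero data and the boundary conditions and regularity of Section 5.

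{\rm(i)} If $\tau_0>0$ and $K$ is large, then $K^{1/2}\|\varphi q\|_{L^2X^{1/3}}\le C\|f\|_{L^2\cV_0'}+C_K\|q\|_{L^2X^{-1}}$.

{\rm(ii)} Let $\tau_0=0$ and let both walls be of type {\rm(N)}. If $q$ has spectrum in $\mathcal C_{2d}$, and $e\cdot U(t,x,\cdot)\in\cP_b$ for all $t,x$ and all unit $e$ with $|e-e_0|\le3d$, then
\[
\|q\|_{L^2X^{1/3}}+\|w\|_{L^2X^{1/2}}\le C\|f\|_{L^2\cV_0'}+C\|q\|_{L^2X^{-1}}.
\]
\end{lemma}
\begin{proof}
Take $\rho=\frac25$, $q_n=A_nq$ and $w_n=A_nw$. Fix $n$ with $q_n\ne0$ and $k=|\xi_n|\ge k_1$, where $k_1$ is large and may depend on $K$. Put
\[
e=\xi_n/k,\qquad\alpha=\e k,\qquad\Lambda(\xi)=K\langle\xi\rangle^{2/3}+\kappa^2|\xi|^2,\qquad\Lambda=\Lambda(\xi_n),\qquad\Gamma=\Lambda+k^{2/3}\le3k^2 .
\]
In case (ii) let $\cN$ be as in Lemma \ref{typeb}. In case (i) let $\cN(\om)=\Gamma^{1/2}\|\varphi\om\|$. Hardy's inequality gives $\|b/\varphi\|\le C\|b\|^{1/2}\|b'\|^{1/2}$ on $H^1_0$, so $\|\om\|_*\le C\Gamma^{-1/4}\|\varphi\om\|$. In both cases we thus have
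\begin{equation}\label{NN}
\Gamma^{1/2}\|\varphi\om\|+\Gamma^{1/2}\|G_\alpha\om\|_\infty+\Gamma^{3/4}\|\om\|_*\le C\cN(\om),\qquad\Gamma^{3/4}\ge k^{1/2}.
\end{equation}

\underline{Freezing in time.} Fix $x$ and let $V(t,z)=e\cdot U(t,x,z)$. We claim that
\begin{equation}\label{tdep}
\|\cN(\om)\|_{L^2_t}\le C\big\|\,\|(\pa_t+\Lambda+ikV-\pa_z^2)\om-ikV''G_\alpha\om\|_*\big\|_{L^2_t}+C\Gamma^{1/2}\|h\|_{L^2_t}
\end{equation}
if $\om$ vanishes at $t=0$ and on the (N) walls, where $h$ collects the values of $(G_\alpha\om)'$ on the (D) walls. Take a partition $\sum\theta_l(t)^2=1$ at scale $k^{-2/5}$. Apply the evolution form of Lemma \ref{noslip} or \ref{typeb} to $\theta_l\om$, with $V$ frozen at a time $t_l\in[0,T]$ in the support of $\theta_l$. On this support
\[
|V-V(t_l)|\le Ck^{-2/5}\varphi,\qquad\|V''-V''(t_l)\|\le Ck^{-2/5}.
\]
By \eqref{NN}, the freezing errors have $*$-norm at most $Ck^{3/5}\Gamma^{-1}\cN(\om)\le Ck^{-1/15}\cN(\om)$. Also $\|\theta_l'\om\|_*\le Ck^{-1/10}\cN(\om)$. Summing the squares over $l$ and absorbing these terms proves \eqref{tdep}.

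\underline{Freezing in frequency.} Let $\psi=G_\alpha q_n$. Then
\[
(\pa_t+\Lambda+ikV-\pa_z^2)q_n-ikV''\psi=A_nf+R_n+R_n',
\]
where
\begin{align*}
R_n&=-[A_n,U]\cdot\na q+[A_n,\pa_z^2U]\cdot\na w,\\
R_n'&=(\Lambda-\Lambda(D))q_n-U\cdot(\na-i\xi_n)q_n+\pa_z^2U\cdot(\na w_n-i\xi_n\psi).
\end{align*}
In the rest of this step all norms include an $L^2$ integration in $(t,x)$. We have $w_n-\psi=G_\alpha E$, where $E=\e^2(|D|^2-k^2)w_n$ and $\|E\|\le Ck^{-3/5}\alpha^2\|w_n\|$. So $\|w_n-\psi\|\le Ck^{-3/5}\|w_n\|$. Since $\pa_zw_n=0$ on the (D) walls, \eqref{tr}, \eqref{hardy} and $\alpha\le k$ give
\[
\|h\|\le Ck^{-3/5}\alpha^{1/2}\|\alpha w_n\|\le Ck^{-1/10}\|\varphi q_n\| .
\]
Multiplication by $U$ is bounded for the $*$-norm. Hence, by \eqref{NN} and \eqref{hardy},
\[
\|R_n'\|_*\le C\big(\Gamma^{1/4}k^{-3/5}+k^{2/5}\Gamma^{-3/4}+k^{2/5}\Gamma^{-1}\big)\cN(q_n)\le Ck^{-1/10}\cN(q_n).
\]
Apply \eqref{tdep} for each $x$ and integrate. For large $k_1$ we get
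\[
\cN(q_n)\le C\|A_nf\|_*+C\Gamma^{-1/2}\|R_n\|.
\]

\underline{Summation.} Since $\Gamma\ge1+\kappa^2k^2$, the square sum of $\|A_nf\|_*$ is at most $C\|f\|_{L^2\cV_0'}^2$. We have $|\na U(z)|_6\le C\varphi(z)$ and $\Gamma\ge(1+K)k^{2/3}$. Lemma \ref{com} with $a=-\frac13$, together with \eqref{hardy}, gives
\[
\sum_n\Gamma^{-1}\|R_n\|^2\le C(1+K)^{-1}\|\varphi q\|_{L^2X^{2/3-\nu}}^2 .
\]
The boxes with $|\xi_n|<k_1$ are controlled by $\|q\|_{L^2X^{-1}}$. In case (i), $\frac23-\nu=\frac13$, and the commutator is absorbed for large $K$. In case (ii), $\frac23-\nu=\frac4{15}<\frac13$, and it is absorbed by interpolation. The bound on $w$ follows from $\|w_n\|\le C\|q_n\|_{L^2_xH^{-1}_z}$.
\end{proof}

\subsection{Proof of Proposition \ref{propG}}
Lemma \ref{var}(i), \eqref{low} and \eqref{ff} give
\[
\|\varphi q\|_{L^2X^{1/3}}+\|w\|_{L^2X^{1/3}}\le(CK^{-1/2}+C_KT^{1/2})Z .
\]
Let $y=\D^{-1/3}e^\Phi\zeta$. The energy estimate for the second equation of \eqref{qz}, with Lemma \ref{com} for $a=-\frac23$ and $b=-\frac13$, reads
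\[
\tfrac12\tfrac d{dt}\|y\|^2+K\|\zeta\|_{X^0}^2+\|\na_\kappa y\|^2\le C\|\zeta\|_{X^0}^2+C\|w\|_{X^{1/3}}\|\zeta\|_{X^0}+\|f'\|_{\cV'}\|y\|_{\cV}.
\]
For large $K$ we deduce $K^{1/2}\|\zeta\|_{L^2X^0}\le C(\|w\|_{L^2X^{1/3}}+Z)$, which completes the proof. \qed

\section{Sobolev estimates: Proof of Proposition \ref{propS}}
In this section $\Phi=0$ and both walls are of type (N). We use the following facts on symbols of type $(1,0)$, periodic in $x$ \cite[Section 18.1]{Ho}. Operators of order zero are bounded on Sobolev spaces. Products and adjoints are given by the product and the conjugate of the symbols, up to one order lower. A symbol $m\ge c>0$ of order zero satisfies $\Re\operatorname{Op}(m)\ge c/2-C\D^{-1}$. These bounds involve finitely many seminorms, and this fixes $s_*$.

\subsection{A hypoelliptic estimate}
\begin{lemma}\label{hypo}
Let $j\in\{1,2\}$, $\sigma=\frac1{j+2}$ and $-\frac12\le a\le0$. Assume $|e\cdot\pa_z^jU|\ge c_0>0$ for all unit $e$ with $|e-e_0|\le3d$. Let $y\in L^2X^{1,1}$ have spectrum in $\mathcal C_{2d}$ and solve $\cL y=f_1+f_2$, with Neumann conditions and $y(0)=0$. Then, for small $T$,
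\[
\|y\|_{L^2X^{a+\sigma}}\le C\big(\|\D^af_1\|_{L^2\cV'}+\|f_2\|_{L^2X^{a-\sigma}}+\|y\|_{L^2X^{-1}}\big).
\]
\end{lemma}
\begin{proof}
Take $\rho=\frac35$ and $y_n=A_ny$. Let $k=|\xi_n|$ be large, $e=\xi_n/k$ and $\Gamma=\kappa^2k^2+k^{2\sigma}\ge k^{1/2}$. Norms below include an integration in $(t,x)$. We claim that
\begin{equation}\label{yn}
\|y_n\|_\Gamma\le C\|\cL y_n\|_* .
\end{equation}
Take a partition $\sum\theta_i(z)^2=1$ at scale $k^{-1/5}$. Its commutators with $\pa_z^2$ have $*$-norms whose $\ell^2$ sum is at most $Ck^{1/5}\Gamma^{-1/2}\|y_n\|_\Gamma\le Ck^{-1/20}\|y_n\|_\Gamma$. By duality, $\sum\|\theta_if\|_*^2\le C\|f\|_*^2$. So we may assume that $y_n$ is supported in $|z-z_i|\le Ck^{-1/5}$.

Put $U^0=U(t,x,z_i)$. Replace $\cL$ by
\[
\pa_t+U^0\cdot\na+\kappa^2k^2+i\xi_n\cdot(U-U^0)-\pa_z^2 .
\]
The error has $L^2$ norm at most $C(k^{2/5}+\Gamma k^{-2/5})\|y_n\|$. Now compose with the flow $X(t,x)$ of $U^0$, whose Jacobian lies in $[\frac12,2]$ for small $T$. For each $x$ we obtain a one-dimensional operator with profile $V=e\cdot(U-U^0)(t,X(t,x),z)$, and $|\pa_tV|\le Ck^{-1/5}$ on the support of $y_n$. Freezing $V$ on time intervals of length $k^{-2/5}$, as in the proof of \eqref{tdep}, costs again $Ck^{2/5}\|y_n\|$ in $L^2$. All these errors have $*$-norm at most $Ck^{-1/10}\|y_n\|_\Gamma$. The evolution form of Lemma \ref{ed} gives \eqref{yn}.

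Multiply \eqref{yn} by $k^a$ and sum the squares. By Lemma \ref{com}, the commutators $[A_n,U]\cdot\na y$ contribute at most $C\|y\|^2_{L^2X^{a-\sigma+2/5}}$. Since $\frac25<2\sigma$, this term is absorbed by interpolation.
\end{proof}

\subsection{Microlocal reduction}
By Lemma \ref{open} and the continuity of $U$, there is $d>0$ with the following property. For each $(x_0,e_0)$, the functions $e\cdot U(t,x,\cdot)$ with $t\le d$, $|x-x_0|\le3d$ and $|e-e_0|\le3d$ all lie in $\cP_a$, or all lie in $\cP_b$. The functions $q$ and $\zeta$ have zero horizontal mean. By a finite partition of unity it suffices to estimate
\[
\tilde q=\Pi q,\qquad\tilde\zeta=\Pi\zeta,\qquad\Pi=\theta(D)\chi(x),
\]
where $\chi$ is supported in $|x-x_0|\le d$ and $\theta$ is a symbol of order zero supported in $\mathcal C_d$.

Let $\tilde w=\Delta_\e^{-1}\tilde q$, with Dirichlet conditions. Then $\na(\Pi w-\tilde w)=\e^2\na\Delta_\e^{-1}[\Delta,\Pi]w$ has norm at most $C\|w\|$. Let $\tilde U=U(t,\Theta(x),z)$, where $\Theta$ maps $\mathbb T^2$ smoothly into $\{|x-x_0|\le3d\}$ and is the identity on the support of $\chi$. The commutators of $\Pi$ with the first-order terms of \eqref{qz} have order zero, and $\kappa^2[\Delta,\Pi]$ is bounded from $L^2$ to $\cV'$. Hence $(\tilde q,\tilde w,\tilde\zeta)$ solves \eqref{qz} with $\tilde U$ in place of $U$, and \eqref{ff} and the second bound of \eqref{low} remain valid.

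We drop the tildes, keeping the original value of $Z$. Now $q,w,\zeta$ have spectrum in $\mathcal C_d$, and $e\cdot U$ lies in the same set $\cP_a$ or $\cP_b$ for all $t,x$ and $|e-e_0|\le3d$.

\subsection{Directions of type (b)}
Lemma \ref{var}(ii) gives $\|q\|_{L^2X^{1/3}}+\|w\|_{L^2X^{1/2}}\le CZ$. Thus $f_2=\pa_zU\wedge\na w$ is bounded by $CZ$ in $L^2X^{-1/2}$. Lemma \ref{hypo} with $j=1$ and $a=-\frac16$ gives $\|\zeta\|_{L^2X^{1/6}}\le CZ$. We conclude by \eqref{low} and the interpolation inequality
\begin{equation}\label{interp}
\|y\|_{L^2X^0}\le\|y\|_{L^2X^{1/20}}^{20/21}\|y\|_{L^2X^{-1}}^{1/21}.
\end{equation}

\subsection{Directions of type (a)}
Let $e(\xi)$ be a symbol of order zero whose values are unit vectors within $3d$ of $e_0$, and which equals $\xi/|\xi|$ on $\mathcal C_{2d}\cap\{|\xi|\ge1\}$. Let $\theta_1$ be a symbol of order zero supported in $\mathcal C_{2d}$ and equal to $1$ on $\mathcal C_d\cap\{|\xi|\ge1\}$. For each $(t,z)$ define
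\[
\mathsf M=\Re\operatorname{Op}\Big(\frac1{|e(\xi)\cdot\pa_z^2U|}\Big)+C_0\D^{-1},\qquad\mathsf Q=\theta_1(D)\operatorname{Op}\Big(\frac{\pa_zU\wedge e(\xi)}{\pa_z^2U\cdot e(\xi)}\Big),
\]
with $C_0$ so large that $\mathsf M\ge c>0$. By \eqref{bg}, these operators, their $z$-derivatives, and their commutators with $\na$ and $U\cdot\na$ are bounded on $L^2_x$, uniformly in $(t,z)$. The operator norms of their $t$-derivatives are bounded in $L^2_z$. Since $q$ vanishes on the walls, it follows that $\|\pa_t\mathsf M\,q\|+\|\pa_t\mathsf Q\,q\|\le C\|\pa_zq\|$. Finally, up to terms of norm at most $C\|w\|\le C\|q\|$,
\begin{equation}\label{symb}
\mathsf M(\pa_z^2U\cdot\na w)=\pm i|D|w,\qquad\mathsf Q(\pa_z^2U\cdot\na w)=S:=\pa_zU\wedge\na w .
\end{equation}

\underline{Estimate of $q$.} Test the first equation of \eqref{qz} with $\mathsf Mq$. The hydrostatic cancellation takes the form $\Re\langle i|D|w,\Delta_\e w\rangle=0$. We obtain
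\[
\tfrac d{dt}\langle\mathsf Mq,q\rangle+c\|\na_\kappa q\|^2\le C\|q\|^2+C\|f\|_{\cV_0'}^2,
\]
and so
\begin{equation}\label{qa}
\|q\|_{L^\infty X^0}+\|q\|_{L^2\cV}\le CZ .
\end{equation}

\underline{Estimate of $\zeta$.} By \eqref{symb} and \eqref{qa}, the function $q_1=\mathsf Qq$ is bounded by $CZ$ in $L^2\cV_0$, and
\[
\cL q_1=S+f_3,\qquad\|f_3\|_{L^2\cV_0'}\le CZ .
\]
It has the same singular source $S$ as $\zeta$, but it satisfies Dirichlet conditions. We cut it off near the walls by the multiplier
\[
\vartheta=\vartheta_0\big(z(1-z)\D^{2/5}\big),
\]
where $\vartheta_0$ is smooth and real, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. This is a symbol of order zero, uniformly in $z$. Put $y=\zeta-\vartheta q_1$. For a smooth test function $b$, not necessarily zero on the walls, we may test the equation of $q_1$ with $\vartheta b$. In the weak Neumann sense this gives
\begin{align*}
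\langle\cL y,b\rangle={}&\langle f',b\rangle+\langle(1-\vartheta)S,b\rangle-\langle f_3,\vartheta b\rangle-\langle[U\cdot\na,\vartheta]q_1,b\rangle\\
&-\langle\pa_z\vartheta\,q_1,\pa_zb\rangle+\langle\pa_zq_1,\pa_z\vartheta\,b\rangle .
\end{align*}
For each mode $\xi$ we have $\|\pa_z\vartheta\|_{L^2_z}\le C\langle\xi\rangle^{1/5}$. Since $S$ vanishes on the walls, we also have
\[
\|(1-\vartheta)\widehat S(\xi)\|_{L^1_z}\le C\langle\xi\rangle^{-4/5}\|\widehat S(\xi)\|_{H^2_z},\qquad\|S\|_{X^{-1,2}}\le C\|w\|_{X^{0,2}}\le C\|q\| .
\]
Using $H^1_z\subset L^\infty_z$ mode by mode, we conclude that $\|\D^{-1/5}\cL y\|_{L^2\cV'}\le CZ$. Lemma \ref{hypo} with $j=2$ and $a=-\frac15$ gives $\|y\|_{L^2X^{1/20}}\le CZ$.

By \eqref{qa}, $q$ and $\vartheta q_1$ are bounded by $CT^{1/2}Z$ in $L^2X^0$. By \eqref{low}, $y$ obeys the same bound in $L^2X^{-1}$. Inequality \eqref{interp} completes the proof of Proposition \ref{propS}. \qed

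\section{Construction of growing modes: Proof of Theorem \ref{thmO}}
\subsection{Choice of the wave vectors}
Some projection of $U$ is monotone, so $U(1)\ne U(0)$. Let $e_0$ be a unit vector orthogonal to $U(1)-U(0)$. Then $V_0=e_0\cdot U$ is not of type (b), and we choose the sign of $e_0$ so that $V_0''<0$. Put
\[
s_0=V_0'(0)>0,\qquad s_1=-V_0'(1)>0 .
\]
Let $\iota=1$ if both walls are of type (D), and $\iota=0$ otherwise. After a reflection in $z$, we may assume that $z=0$ is a (D) wall, and that $s_0\ge s_1$ if $\iota=1$.

Let $R$ be a large constant, fixed below. Every point of $\mathbb R^2$ is within distance one of $\mathbb Z^2$. Hence there are lattice points $\xi=ke$, with $k=|\xi|\to\infty$ and $e\to e_0$, such that $V=e\cdot U$ satisfies
\[
V(1)-V(0)=\delta\big((s_0+s_1)R+o(1)\big),\qquad\delta=k^{-1/3}.
\]
Let $\gamma$ range over a compact subset of $\{\Im\gamma>0\}$, and put $c=V(0)+\delta(s_1R+\gamma)$ and $\la=-ikc$. Then $\Re\la=k^{2/3}\Im\gamma$, and $(V(j)-c)/\delta\to d_j$, where
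\[
d_0=-s_1R-\gamma,\qquad d_1=s_0R-\gamma .
\]
It suffices to find $\psi\ne0$ with
\begin{equation}\label{HOS}
\mathcal O\psi:=ik\big((V-c)\psi''-V''\psi\big)-\psi''''=0,
\end{equation}
such that $\psi=\psi'=0$ on the (D) walls and $\psi=\psi''=0$ on an (N) wall. Indeed, we then take $w=-ik\psi$ and $u=\psi'e+be^\perp$, where $Lb=-w\,e^\perp\cdot U'$ with the homogeneous conditions \eqref{BC}. This problem is solvable since $\Re\la>0$, and \eqref{HOS} says that the pressure is independent of $z$.

\subsection{Four solutions}
Let $\Ai_1$ and $\Ai_2$ be the first and second primitives of the Airy function that decay at $+\infty$. Put
\[
\Psi_j(Y)=\Ai_2\big(e^{i\pi/6}s_j^{1/3}(Y+d_j/s_j)\big),\qquad\text{so that}\qquad\Psi_j''''=i(s_jY+d_j)\Psi_j''.
\]
Define $\Psi_{j,k}$ in the same way, with $|V'(j)|$ and $(V(j)-c)/\delta$ in place of $s_j$ and $d_j$. Let
\[
\phi_1=V-c,\quad\phi_2=\delta(V-c)\int_{1/2}^z\frac{dz'}{(V-c)^2},\quad\phi_3=\delta\Psi_{0,k}\Big(\frac z\delta\Big),\quad\phi_4=\delta\Psi_{1,k}\Big(\frac{1-z}\delta\Big).
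\]
We have $|V-c|\sim r:=\delta+z(1-z)$. The functions $\phi_1,\phi_2$ solve the inviscid equation. From $\phi_2''=\delta V''\int_{1/2}^z(V-c)^{-2}$ we get $|\phi_2''|\le C\delta/r$ and $|\phi_2''''|\le C\delta/r^3$. Taylor's formula at the walls gives $|\mathcal O\phi_3|\le Ck\delta e^{-z/\delta}$, and similarly for $\phi_4$. In all four cases $\|\mathcal O\phi_i\|\le C\delta^{-3/2}$.

By Lemma \ref{typea} with $\alpha=0$, there are exact solutions $\psi_i=\phi_i+G_0\om_i$ of \eqref{HOS}, with $\om_i\in H^1_0$ and $\|\om_i\|\le Ck^{-2/3}\delta^{-3/2}=C\delta^{1/2}$. They are holomorphic in $\gamma$. An integration by parts near each wall shows that $\phi_2(0)/\delta\to-1/s_0$ and $\phi_2(1)/\delta\to1/s_1$. Also $\phi_2'=O(\delta|\log\delta|)$. So for $\psi=\sum a_i\psi_i$ we have, locally uniformly in $\gamma$,
\begin{align*}
\psi(j)/\delta&\to a_1d_j-(-1)^ja_2/s_j+a_{3+j}\Psi_j(0),\\
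(-1)^j\psi'(j)&\to a_1s_j+a_{3+j}\Psi_j'(0),\\
\delta\psi''(j)&\to a_{3+j}\Psi_j''(0).
\end{align*}
Suppose that $\Psi_j'(0)\Psi_j''(0)\ne0$ for $j=0,1$. These limits show that the $\psi_i$ are linearly independent for large $k$. Eliminating $a_2,a_3,a_4$, we see that the determinant of the four normalized boundary conditions converges to a nonvanishing factor times
\begin{equation}\label{disp}
\mathcal D(\gamma)=(s_0+s_1)\gamma-s_0^2\ell_0-\iota s_1^2\ell_1,\qquad\ell_j=-\Psi_j(0)/\Psi_j'(0).
\end{equation}
By Hurwitz's theorem, it remains to find an isolated zero of $\mathcal D$ with $\Im\gamma>0$.

\subsection{The dispersion relation}
For $p=0,1,2$ and $|\arg y|\le\frac{11}{12}\pi$, with $\Ai_0=\Ai$, one has \cite[Appendix]{DR}
\[
\Ai_p(y)=\frac{(-1)^p}{2\sqrt\pi}\,y^{-\frac{2p+1}4}e^{-\frac23y^{3/2}}\Big(1-\frac{12p^2+24p+5}{48}\,y^{-3/2}+O(|y|^{-3})\Big)
\]
as $|y|\to\infty$. For $|\gamma|\le1$ and large $R$, the arguments of $e^{i\pi/6}d_0$ and $e^{i\pi/6}d_1$ are close to $-\frac{5\pi}6$ and $\frac\pi6$. Hence $\Psi_j'(0)\Psi_j''(0)\ne0$, and with the principal square root
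\[
\ell_j=(id_j)^{-1/2}+\frac{5is_j}{4d_j^2}+O(R^{-7/2}).
\]
By Rouch\'e's theorem, $\mathcal D$ has exactly one zero in $|\gamma|<1$. It satisfies
\begin{equation}\label{gam}
(s_0+s_1)\gamma=R^{-1/2}\big(s_0^2s_1^{-1/2}e^{i\pi/4}+\iota s_1^2s_0^{-1/2}e^{-i\pi/4}\big)+O(R^{-3/2}).
\end{equation}
If $\iota=0$ or $s_0>s_1$, this gives $\Im\gamma>0$ for large $R$.

In the remaining case $\iota=1$ and $s_0=s_1$. Put $P=s_0R$. Then \eqref{gam} gives $\gamma=s_0(2P)^{-1/2}+O(R^{-3/2})$, and the equation $\mathcal D=0$ becomes
\[
\frac{2\gamma}{s_0}=\sqrt2\,P^{-1/2}-\frac{i\gamma}{\sqrt2}P^{-3/2}+\frac{5is_0}2P^{-2}+O(R^{-7/2}).
\]
Therefore $\Im\gamma=R^{-2}+O(R^{-3})>0$.

In every case we can fix $R$ so that the zero $\gamma_R$ has positive imaginary part. For all large $k$ in our sequence, \eqref{HOS} then has a nonzero solution satisfying the boundary conditions, with $\Re\la\ge\frac12k^{2/3}\Im\gamma_R$. This proves Theorem \ref{thmO}. \qed

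\end{document}
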